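\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\Const}{Const}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lam}{\Lambda}
\newcommand{\fA}{\mathfrak A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}

\begin{document}

\title[Absence of gaps for typical multi-frequency potentials]
{Grand ensembles and the Chulaevsky--Sinai conjecture:\\
absence of gaps for typical multi-frequency potentials}
\author{Claude}
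\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Schr\"odinger operators on $\Z^d$, $d\ge1$, with potentials generated
by a Diophantine shift or skew shift of a torus of dimension at least two. We
prove that for almost every hull, in the sense of prevalence, the spectrum is a
single interval at all sufficiently large couplings. This holds in each class
$C^r$, $1/2<r\le\infty$, and in the real-analytic classes, and the exceptional
hulls do not depend on the frequency. The proof combines an exclusion of
parameters in the hull, uniform in the phase, with a connectedness argument.
\end{abstract}
\maketitle

\section{Introduction. Statement of the results.}

The subject of this paper is the spectrum, as a set, of the operators
\begin{equation}\label{eq:H}
(H(\om)u)(x)=\sum_{y:\,\|y-x\|_1=1}u(y)+g\,v(T^x\om)\,u(x),\qquad x\in\Z^d,
\end{equation}
acting in $\ell^2(\Z^d)$. Here $T$ is an action of $\Z^d$ on the torus $\T^\nu$,
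the point $\om\in\T^\nu$ is the phase, $g>0$ is the coupling, and the function
$v:\T^\nu\to\R$ is the \emph{hull}. If $T$ is minimal and $v$ is continuous,
the spectrum does not depend on $\om$.

For shifts with $d=\nu=1$ and large $g$, the usual outcome is a Cantor set; see
Sinai \cite{Sin} for cosine-like hulls and Goldstein and Schlag \cite{GS} for
analytic ones. Chulaevsky and Sinai \cite{CS} conjectured that a second
frequency changes the picture: for generic smooth hulls and large $g$, the
spectrum should be an interval. Kr\"uger \cite{Kr} showed that the spectra of
certain skew-shift operators contain intervals. The closest earlier result is
that of Goldstein, Schlag and Voda \cite{GSV}. They proved the conjecture for
Diophantine shifts, $d=1$, and real-analytic hulls in an explicit class, defined
by non-degeneracy and transversality conditions. Their proof relies on large
deviation bounds for analytic transfer matrices. To our knowledge, the
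conjecture has remained open for typical hulls of class $C^r$ or $C^\infty$, as
have its versions for $d\ge2$ and for the skew shift. Recent progress on $\Z^d$,
such as \cite{CSZ}, concerns localization and the density of states. Some
regularity is needed: for $d=1$, a Baire generic \emph{continuous} hull gives a
Cantor spectrum \cite{ABD}.

We settle these cases, with ``generic'' understood in the sense of measure. The
starting point is Chulaevsky's method of grand ensembles \cite{C09,C12,C14};
see also Chan \cite{Chan} for a related variation of the potential. The hull is
made to depend on infinitely many independent parameters. Since orbits return
slowly, the parameters can move different pieces of an orbit independently.
This gives a Wegner-type bound in the parameter space, which a finite net in the
phase space makes valid for all phases at once. In those works the aim is
localization. We apply the idea to several nearby orbits simultaneously, and
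deduce that double resonances cannot fill a connected set of phases in a plane.
The level set of an eigenvalue does contain such a connected set, so it can be
followed through all scales. That the additional direction in the torus should
be used to avoid double resonances is an idea of \cite{CS,Kr,GSV}. We implement
it without differentiating eigenvalues.

\subsection{Assumptions on the dynamical system}

Let $|x|$ be the max-norm on the lattice and $\dist$ the Euclidean distance on
$\T^\nu=\R^\nu/\Z^\nu$. We treat a whole family of actions $T=T_\alpha$, with
$\alpha$ in a compact set $\fA\subset\R^b$. As in \cite{C09}, we require
uniformly slow returns and polynomial divergence: for some integer $A\ge1$ and
all $\alpha,\alpha'\in\fA$, $\om,\om'\in\T^\nu$,
\begin{align}
\dist(T_\alpha^x\om,T_\alpha^y\om)&\ge A^{-1}|x-y|^{-A}\qquad(x\ne y),
\tag{USR}\label{USR}\\
\dist(T_\alpha^x\om,T_{\alpha'}^x\om')&\le
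A(1+|x|)^A\big(\dist(\om,\om')+|\alpha-\alpha'|\big).\tag{DIV}\label{DIV}
\end{align}
The first example is the shift $T^x_\alpha\om=\om+\alpha x$, where $\alpha$ is a
$\nu\times d$ matrix. We call it Diophantine if
$\dist(\alpha x,\Z^\nu)\ge A^{-1}|x|^{-A}$ for some $A$ and all $x\neq0$. The
second example, for $d=1$, is the skew shift
$\om\mapsto(\om_1+\alpha,\om_2+\om_1,\dots,\om_\nu+\om_{\nu-1})$ with a
Diophantine number $\alpha$. In both cases the Diophantine frequencies form a
countable union of sets $\fA$ as above.

\subsection{The ensemble of hulls}

Let $\{\chi_m,\ m\in\Z^\nu\}$ be the real trigonometric basis: $\chi_0=1$, and
$\{\chi_m,\chi_{-m}\}$ consists of $\cos2\pi m\cdot\om$ and $\sin2\pi m\cdot\om$,
one sign of $m$ being chosen in each pair. Fix a H\"older function $v_0$ of
exponent $\kappa\in(1/2,1]$, and amplitudes such that, for some integer $B\ge1$,
\[
a_m\ge\exp\big(-B(1+|m|)^B\big),\qquad \sum_m(1+|m|)\,a_m<\infty .
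\]
Our ensemble is
\begin{equation}\label{eq:ens}
v(\om;\theta)=v_0(\om)+\sum_{m\in\Z^\nu}a_m\theta_m\chi_m(\om),
\end{equation}
where the $\theta_m$ are independent and uniform on $[-1,1]$, with joint law
$\mu$. The random part may be arbitrarily small, and it may be an entire
function.

\begin{theorem}\label{thm}
Let $d\ge1$, $\nu\ge2$, and assume \eqref{USR} and \eqref{DIV}. For
$\mu$-almost every $\theta$ there is $g_0(\theta)<\infty$ such that the following
holds for all $g\ge g_0(\theta)$ and all $\alpha\in\fA$. Let $E_-$ and $E_+$ be
the infimum and the supremum of $\bigcup_\om\spec H(\om)$. Then every
$E\in(E_-,E_+)$ is an eigenvalue of $H(\om)$ for some $\om$. In particular, if
$T_\alpha$ is minimal, then
\[
\spec H(\om)=[E_-,E_+]\qquad\text{for every }\om\in\T^\nu .
\]
\end{theorem}

A Borel subset of a complete metric linear space is \emph{prevalent} \cite{HSY}
if some compactly supported probability measure gives full measure to all its
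translates. Prevalent sets are dense, and they are stable under countable
intersections.

\begin{corollary}\label{cor}
Let $d\ge 1$, $\nu\ge2$. Let $X$ be $C^r(\T^\nu)$ with $1/2<r\le\infty$, or the
space of real-analytic functions with a bounded holomorphic extension to a given
strip. There is a prevalent set of $v\in X$ with the following property. For
every minimal Diophantine shift, and for every Diophantine skew shift when $d=1$,
the spectrum of \eqref{eq:H} is an interval for all $g\ge g_0(v,\alpha)$.
\end{corollary}

These statements do not single out any particular hull, so they do not cover the
explicit examples of \cite{GSV}. We make no claim about Baire genericity.

\section{Modes and separation bounds for the hull}

\subsection{Notation}

We divide \eqref{eq:H} by $g$. From now on $H(\om)=\eps\Delta+v(T^x\om)$, where
$\Delta$ is the adjacency operator and $|\eps|\le1$. All vectors are real.

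Put $\Lam_L(x)=\{y\in\Z^d:|y-x|\le L\}$. A \emph{region} is a nonempty set
$R\setminus R'$, where $R$ is a finite lattice rectangle and $R'$ is a rectangle
or is empty. A nonempty intersection of a region with a cube is a region, and
$\Lam_L(x)$ contains at most $(2L+2)^{4d}$ regions. We write $H_D$ for the
restriction of $H$ to $\ell^2(D)$.

Fix an integer $M>(3\nu+b+2)/(2\kappa-1)$ and set
\begin{gather*}
J=2(\nu+b+2),\qquad p=B(6A+2)+3d+2,\qquad q=2p+2,\qquad Q=q^4,\\
\delta_L=e^{-\sqrt L},\qquad
\eta_\ell=2\delta_{\ell^q}=2\exp(-\ell^{p+1}),\qquad
L_-=\lfloor L^{1/q}\rfloor .
\end{gather*}
Scales $\ell,L$ are integers. The word ``large'' and the constants in $O(\cdot)$
refer only to $d,\nu,\fA,A,B,\kappa,M$ and a bound for the $C^\kappa$ norm of $v$.
In \eqref{eq:ens} this norm is bounded uniformly in $\theta$. By \eqref{DIV},
\begin{equation}\label{eq:hol}
|v(T^x_\alpha\om)-v(T^x_{\alpha'}\om')|\le\Const\,(1+|x|)^A
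\big(\dist(\om,\om')+|\alpha-\alpha'|\big)^\kappa .
\end{equation}
Since $2\kappa>1$, a change of $\om$ by $t^2$ changes $H_{\Lam_L(0)}(\om)$ by at
most $t/4$, provided that $t$ is smaller than a suitable negative power of $L$.

\begin{definition*}
Given $v,\alpha,\eps,E$, an \emph{$\ell$-mode} at the phase $\om$ consists of
\begin{itemize}
\item a region $D\subset\Lam_{\ell^Q}(0)$;
\item a \emph{core} $K$, which is the intersection of $D$ with a union of at most
$J$ cubes of radius $\ell^3$;
\item a unit vector $\psi\in\ell^2(D)$ such that
\begin{equation}\label{eq:mode}
\|(H_D(\om)-E)\psi\|\le\eta_\ell,\qquad
\|\one_{D\setminus K}\psi\|\le e^{-\ell^{3/2}}.
\end{equation}
\end{itemize}
\end{definition*}
The number of possible pairs $(D,K)$ is $\ell^{O(1)}$.

\subsection{Interpolation on pieces of orbits}

Let $n\le\max(J+1,2M)$. Consider phases $\om_1,\dots,\om_n$, not necessarily
distinct, and cores $K_1,\dots,K_n$. We call this collection \emph{separated} if
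the points $T^x\om_i$, for distinct pairs $(i,x)$ with $x\in K_i$, are at mutual
distance at least $e^{-3\ell}$.

\begin{lemma}\label{lem:interp}
For large $\ell$ and any separated collection, there are real trigonometric
polynomials $h_1,\dots,h_n$ of degree $O(\ell^{6A+2})$ such that
$\|h_j\|_\infty\le e^{O(\ell)}$ and
\[
|h_j(T^x\om_i)-\one_{\{i=j\}}|\le e^{-\ell}\qquad\text{for }x\in K_i .
\]
\end{lemma}

\begin{proof}
Let $Z_i=\{T^x\om_i:x\in K_i\}$ and $Z=\bigcup_iZ_i$, so that $|Z|=O(\ell^{3d})$.
By \eqref{USR}, $Z$ is a union of at most $nJ$ sets, each of which is
$s$-separated with $s=A^{-1}(2\ell^3)^{-A}$. Hence for $z\in Z$ the set
$Z(z)=\{y\in Z:0<\dist(y,z)<s/2\}$ has at most $nJ$ elements.

The function $S(\om)=\nu^{-1}\sum_i\sin^2(\pi\om^{(i)})$, where $\om^{(i)}$ are
the coordinates of $\om$, is a trigonometric polynomial with
$4\nu^{-1}\dist(\om,0)^2\le S(\om)\le1$. Put $N=\lceil\nu\ell^2/s^2\rceil$ and
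\[
P_z(\om)=\big(1-S(\om-z)\big)^N\prod_{y\in Z(z)}\frac{S(\om-y)}{S(z-y)} .
\]
The product is at most $(\nu e^{6\ell})^{nJ}=e^{O(\ell)}$. We have $P_z(z)=1$,
and $P_z=0$ on $Z(z)$. At the other points of $Z$,
$|P_z|\le(1-s^2/\nu)^Ne^{O(\ell)}\le e^{-\ell^2+O(\ell)}$. It remains to take
$h_j=\sum_{z\in Z_j}P_z$.
\end{proof}

\section{Exclusion of multiple resonances}

\subsection{A Wegner-type bound for several modes}

The polynomials $h_j$ cannot be controlled along entire regions. The
concentration of the modes on their cores makes up for this.

\begin{lemma}\label{lem:weg}
Let $\ell$ be large. Fix $\alpha,\eps,E$, phases $\om_i$ and pairs $(D_i,K_i)$,
$1\le i\le n$, forming a separated collection. Consider the event that for every
$i$ some unit vector $\psi_i\in\ell^2(D_i)$ satisfies \eqref{eq:mode} for
$(\om_i,D_i,K_i)$, with $2\eta_\ell$ in place of $\eta_\ell$. Its $\mu$-measure
is at most $\eta_\ell^{\,n}e^{O(\ell^p)}$.
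\end{lemma}

\begin{proof}
Write $\eta=\eta_\ell$. Cover the unit ball of $\R^{K_i}$ by at most $21^{|K_i|}$
closed balls of radius $1/10$. Prescribing, for each $i$, a ball containing
$\one_{K_i}\psi_i$, we cover the event by $e^{O(\ell^{3d})}$ closed sets. Let
$\Theta'$ be one of them.

Suppose that $\theta,\theta'\in\Theta'$ have hulls with $v'-v=\sum_jt_jh_j$, and
let $\psi_i,\psi_i'$ be the corresponding vectors. Choose $i$ with
$|t_i|=|t|:=\max_j|t_j|$. Since $\|\psi_i-\psi_i'\|\le1/4$, we have
$\langle\psi_i,\psi_i'\rangle\ge9/10$. Let $W(x)=(v'-v)(T^x\om_i)$; this is the
difference of the two operators on $D_i$. By their symmetry,
\[
|\langle\psi_i,W\psi_i'\rangle|
=\big|\langle\psi_i,(H'_{D_i}-E)\psi_i'\rangle
-\langle(H_{D_i}-E)\psi_i,\psi_i'\rangle\big|\le4\eta .
\]
On the other hand, $|W-t_i|\le ne^{-\ell}|t|$ on $K_i$, and
$|W-t_i|\le e^{O(\ell)}|t|$ everywhere. Therefore
\[
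|\langle\psi_i,(W-t_i)\psi_i'\rangle|
\le\big(ne^{-\ell}+e^{O(\ell)-2\ell^{3/2}}\big)|t|\le|t|/10 .
\]
It follows that $|t|\le5\eta$.

Now expand $h_j=\sum_ma_mw_{j,m}\chi_m$. Only $N_1=\ell^{O(1)}$ indices $m$ occur,
and $|w_{j,m}|\le2\|h_j\|_\infty/a_m\le\exp(\ell^{p-1})$. By the previous
paragraph, the translates
\[
\Theta'+\sum_jt_jw_j,\qquad t\in(6\eta\Z)^n\cap[0,e^{-\ell^p}]^n,
\]
are pairwise disjoint. There are at least $(e^{-\ell^p}/6\eta)^n$ of them. They
lie in the product obtained by enlarging the $N_1$ relevant factors $[-1,1]$ to
$[-1-N_1^{-1},1+N_1^{-1}]$, an operation which multiplies the volume by at most
$e$. Thus $\mu(\Theta')\le e\,(6\eta e^{\ell^p})^n$, and the lemma follows.
\end{proof}

\subsection{Good hulls}

Let $e_1,e_2$ be the first two coordinate vectors of $\R^\nu$. We call a hull
\emph{$\ell$-good} if none of the following occurs, for any $\alpha\in\fA$,
$|\eps|\le1$, $E\in\R$ and $\om\in\T^\nu$:
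\begin{enumerate}
\item[(a)] the phase $\om$ carries $J+1$ $\ell$-modes with pairwise disjoint cores;
\item[(b)] each of the phases $\om+ie^{-2\ell}e_1$, $1\le i\le J+1$, carries an
$\ell$-mode;
\item[(c)] for some orthonormal $f,f'\in\R^\nu$ and some
$t_1,\dots,t_M\in[-e^{-\ell},e^{-\ell}]$, each of the phases
$\om+ie^{-2\ell}f+t_if'$, $1\le i\le M$, carries two $\ell$-modes with disjoint
cores.
\end{enumerate}
In (c), each phase brings one new free parameter and two new conditions. This is
the count behind the absence of gaps.

\begin{lemma}\label{lem:good}
For large $\ell$, $\mu\{\theta:v(\cdot;\theta)\text{ is not $\ell$-good}\}\le
e^{-\ell^p}$. Hence almost every hull \eqref{eq:ens} is $\ell$-good for all large
$\ell$.
\end{lemma}

\begin{proof}
The collections in (a)--(c) are separated. Indeed, distinct phases $\om',\om''$
in a collection satisfy $e^{-2\ell}\le\dist(\om',\om'')\le3e^{-\ell}$. For
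$x\ne y$ in $\Lam_{\ell^Q}(0)$, whether or not $\om'=\om''$, conditions
\eqref{USR} and \eqref{DIV} give
\[
\dist(T^x\om',T^y\om'')\ge A^{-1}(2\ell^Q)^{-A}-\ell^{O(1)}e^{-\ell}\ge e^{-3\ell}.
\]
If $x=y$, the phases are distinct, because cores at the same phase are disjoint.
Then \eqref{DIV}, applied to $T^{-x}$, gives
$\dist(T^x\om',T^x\om'')\ge\ell^{-O(1)}e^{-2\ell}\ge e^{-3\ell}$.

Modes exist only for $|E|\le\|v\|_\infty+2d+1$. So the continuous parameters range
over a bounded subset of $\R^P$, where
\[
\begin{array}{lll}
P=\nu+b+2,& n=J+1&\text{in (a) and (b)},\\
P=M+3\nu+b+2,& n=2M&\text{in (c)},
\end{array}
\]
and $n$ is the number of modes. In each case $n>P/\kappa$.

Choose inside the parameter set a net of mesh $(\eta_\ell e^{-\ell})^{1/\kappa}$,
with at most $\eta_\ell^{-P/\kappa}e^{O(\ell)}$ points. By \eqref{eq:hol}, passing
to the nearest point of the net changes each $H_D-E$ by at most $\eta_\ell$. We
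apply Lemma~\ref{lem:weg} and sum over the net and over the $\ell^{O(1)}$ choices
of regions and cores. The total is at most
$\eta_\ell^{\,n-P/\kappa}e^{O(\ell^p)}\le e^{-\ell^p}$. The last assertion is the
Borel--Cantelli lemma.
\end{proof}

\section{Decay of solutions in finite regions}\label{sec:msa}

The rest of the proof is deterministic. We fix a hull $v\in C^\kappa$ and a large
$\ell_*$ such that $v$ is $\ell$-good for all $\ell\ge\ell_*$. Put
\[
L_1=\ell_*^q,\qquad L_2=L_1^{q^2},\qquad \eps_0=e^{-L_2},\qquad
r(L)=\begin{cases}0,&L\le L_2,\\ L,&L>L_2.\end{cases}
\]
We assume $|\eps|\le\eps_0$, so that $g_0=1/\eps_0$. Given $\alpha,\eps,E,\om$ and
$L\ge L_1$, let
\[
\gamma_L(x)=\min\big\{\dist(E,\spec H_D(\om)):\ D\subset\Lam_{r(L)}(x)
\text{ is a region}\big\}.
\]
The site $x$ is \emph{$L$-regular} if $\gamma_L(x)\ge\delta_L$. The next lemma is
a multi-scale induction of the familiar kind \cite{FS,DK}, valid here for every
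phase and every energy.

\begin{lemma}\label{lem:msa}
For all $L\ge L_1$ and all $\alpha,\eps,E,\om$, the following statements hold.
\begin{enumerate}
\item[(i)] If $D$ is a region, $x\in D$ is $L$-regular and $u\in\ell^2(D)$, then
\[
|u(x)|\le\tfrac12\max_{\Lam_{L+1}(x)}|u|
+\delta_L^{-2}\max_{D\cap\Lam_L(x)}|(H_D-E)u| .
\]
\item[(ii)] If $\gamma_L(x)\le2\delta_L$ and $\Lam_L(x)\subset\Lam_{(L_-)^Q}(0)$,
there is an $L_-$-mode whose region lies in $\Lam_{r(L)}(x)$.
\item[(iii)] A cube of radius $L^{q^2+1}$ contains at most $J$ sites with
$\gamma_L\le2\delta_L$ at mutual distances greater than $2L$. In particular, all
its sites with $\gamma_L\le2\delta_L$ are covered by $J$ cubes of radius $2L$.
\item[(iv)] Let a region $D\subset\Lam_{L^Q}(0)$ lie in a cube of radius
$L^{q^2+1}$. If $\dist(E,\spec H_D)\le\eta_L$, there is an $L$-mode with region $D$.
\end{enumerate}
\end{lemma}

We first record two consequences of (i). Suppose that every site of
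$D\cap\Lam_{n(L+1)}(x)$ is regular at some scale in $[L_1,L]$. Iterating (i)
$n$ times, we get
\begin{equation}\label{eq:iter}
|u(x)|\le2^{-n}\max_{\Lam_{n(L+1)}(x)}|u|
+2\delta_L^{-2}\max_{D\cap\Lam_{n(L+1)}(x)}|(H_D-E)u| .
\end{equation}
If every site of $D$ is regular at some scale in $[L_1,L]$, then (i) at a maximum
point of $|u|$ gives
\begin{equation}\label{eq:inv}
\|(H_D-E)^{-1}\|\le2\delta_L^{-2}
\end{equation}
in $\ell^\infty(D)$. The matrix being symmetric, this also holds in $\ell^2(D)$.

\begin{proof}[Proof of Lemma \ref{lem:msa}]
We use induction on $L$, and write $\ell=L_-$. Note that $\ell\ge\ell_*$ and
$2\delta_L\le\eta_\ell$.

\emph{Statements (i) and (ii) for $L\le L_2$.} Here $\gamma_L(x)=|v(T^x\om)-E|$.
Statement (i) follows from the equation at the site $x$, since
$2d|\eps|\le\delta_L/2$. For (ii), take $D=K=\{x\}$.

\emph{Statements (i) and (ii) for $L>L_2$.} Now $L_1\le\ell<L\le\ell^{q^2+1}$, so
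(ii) follows from (iv) at scale $\ell$.

To prove (i), let $U=\max_{\Lam_{L+1}(x)}|u|$ and
$F=\max_{D\cap\Lam_L(x)}|(H_D-E)u|$. By (iii) at scale $\ell$, the distances from
$x$ to the sites of $\Lam_L(x)$ which are not $\ell$-regular lie in $J$ intervals
of length $4\ell$. Hence there is an integer $s$ such that
$[s-\frac L{4J+4},s+\frac L{4J+4}]$ lies in $[0,L]$ and contains none of these
distances. For $y\in D$ with $|y-x|=s+1$, we apply \eqref{eq:iter} at scale $\ell$
with $n=\lceil L^{2/3}\rceil$, obtaining
$|u(y)|\le2^{-n}U+2\delta_\ell^{-2}F$.

The region $D'=D\cap\Lam_s(x)$ lies in $\Lam_L(x)$, so
$\|(H_{D'}-E)^{-1}\|\le\delta_L^{-1}$. The equation for $u$ on $D'$ yields
\[
|u(x)|\le\delta_L^{-1}|D'|^{1/2}\Big(F+2d\big(2^{-n}U+2\delta_\ell^{-2}F\big)\Big)
\le\tfrac12U+\delta_L^{-2}F .
\]

\emph{Statement (iii).} Replacing $\om$ by a point of its orbit, we may center the
cube at $0$. We have $L^{q^2+1}+L\le\ell^Q$. By (ii), $J+1$ sites as in (iii) would
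give $J+1$ $\ell$-modes with disjoint regions. This is excluded by (a).

\emph{Statement (iv).} Let $\psi$ be a normalized eigenvector of $H_D$ with
eigenvalue within $\eta_L$ of $E$. Enlarge the $J$ cubes given by (iii) to radius
$L^3$, and let $K$ be the intersection of their union with $D$. For
$x\in D\setminus K$, inequality \eqref{eq:iter} applies with
$n=\lfloor L^2/2\rfloor$, and gives $|\psi(x)|\le2^{-n}+2\delta_L^{-2}\eta_L$.
Since $|D|=L^{O(1)}$, we get $\|\one_{D\setminus K}\psi\|\le e^{-L^{3/2}}$.
\end{proof}

\section{Absence of gaps}

Functions of the phase are now regarded as periodic functions on $\R^\nu$. A
\emph{continuum} is a nonempty compact connected set. We use two classical facts;
see \cite{New} and \cite[Chapter V]{Nad}.
\begin{enumerate}
\item[(T1)] If a continuous function on a closed planar rectangle is positive on
one side and negative on the opposite side, then its zero set contains a
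continuum meeting the other two sides.
\item[(T2)] If a continuum $\Gamma$ contains the center of a closed ball and a
point outside it, then the component of the center in the intersection of
$\Gamma$ with the ball meets the boundary of the ball.
\end{enumerate}

\subsection{Following a level set through the scales}

Fix $\alpha,\eps,E$ and a closed two-dimensional rectangle $\cR\subset\R^\nu$. We
start from a scale $\ell_0$ and a cube $C$ in one of two situations:
\begin{enumerate}
\item[(I)] $\ell_0=L_2$ and $C=\{0\}$;
\item[(II)] $\ell_0>L_2$, $C=\Lam_{\lfloor\ell_0/2\rfloor}(0)$, and for some
$\ell\in[L_1,(\ell_0)_-]$ all sites of $\Lam_{2\ell_0}(0)\setminus C$ are
$\ell$-regular for all $\om\in\cR$.
\end{enumerate}
Set
\[
\ell_k=\ell_0^{q^k},\qquad \Lam^k=\Lam_{r(\ell_k)}(0),\qquad
D_k=\Lam^k\setminus C,\qquad \tau_k=\exp(-\ell_k^{2/3}).
\]
Suppose that $H_{D_k}-E$ is invertible, or that $D_k$ is empty. For $c\in\R^C$,
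let $U_kc$ be the function supported in $\Lam^k$ which equals $c$ on $C$ and solves
$(H-E)u=0$ on $D_k$. Then
\begin{equation}\label{eq:schur}
(H-E)U_kc=F_kc+Y_kc,\qquad
F_k=H_C-E-\eps^2\one_C\Delta(H_{D_k}-E)^{-1}\Delta\one_C ,
\end{equation}
where $Y_kc$ is supported on the outer boundary of $\Lam^k$. Let $\varphi_k(\om)$
be the largest eigenvalue of the Schur complement $F_k$. The function $\varphi_0$
is defined on all of $\cR$. In case (I) it equals $v-E$, and in case (II) we use
\eqref{eq:inv}.

\begin{lemma}\label{lem:cont}
Assume (I) or (II). Suppose that $\varphi_0>2\tau_0$ on one side of $\cR$, that
$\varphi_0<-2\tau_0$ on the opposite side, and that these sides have length at
least $e^{-(\ell_0)_-}$. Then $E$ is an eigenvalue of $H(\om)$ for some $\om\in\cR$.
\end{lemma}

\begin{proof}
Write $n_k=(\ell_k)_-$, so that $n_{k+1}=\ell_k$. Define closed sets $\cG_0=\cR$ and
\[
\cG_{k+1}=\big\{\om\in\cG_k:\ \text{all $x$ with }2r(\ell_k)<|x|\le2\ell_{k+1}
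\text{ are $\ell_k$-regular}\big\}.
\]

\emph{Step 1: the Schur complements converge.} On $\cG_k$, every site of $D_k$ is
regular at some scale in $[L_1,n_k]$. By \eqref{eq:inv}, $\varphi_k$ is defined and
continuous on $\cG_k$, and $\|U_kc\|_\infty\le4d\delta_{n_k}^{-2}$ when $\|c\|=1$.
We claim that
\begin{equation}\label{eq:Y}
\|Y_k\|\le\exp(-\ell_k^{3/4})\qquad\text{on }\cG_k .
\end{equation}
For $k=0$ in case (I), this follows from $|\eps|\le e^{-\ell_0}$. Otherwise, apply
\eqref{eq:iter} to $u=\one_{D_k}U_kc$ at a site with $|x|=\ell_k$, taking $L=n_k$ and
$n=\lceil\ell_k^{4/5}\rceil$. The source $(H_{D_k}-E)u$ is supported on sites
adjacent to $C$, hence vanishes in $\Lam_{n(L+1)}(x)$. So
$|u(x)|\le2^{-n}\cdot4d\delta_{n_k}^{-2}$, and \eqref{eq:Y} follows.

On $\cG_{k+1}$, the function $w=U_{k+1}c-U_kc$ is supported in $D_{k+1}$. By
\eqref{eq:schur},
\[
(H_{D_{k+1}}-E)w=-Y_kc,\qquad (F_{k+1}-F_k)c=\eps\one_C\Delta w .
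\]
By \eqref{eq:inv} and \eqref{eq:Y},
$\|w\|\le2\delta_{\ell_k}^{-2}\exp(-\ell_k^{3/4})\|c\|$. Consequently, on $\cG_{k+1}$,
\begin{equation}\label{eq:conv}
\|U_{k+1}-U_k\|\le\tau_k,\qquad\|F_{k+1}-F_k\|\le\tau_k,\qquad
|\varphi_{k+1}-\varphi_k|\le\tau_k .
\end{equation}

\emph{Step 2: one level set for all scales.} By Tietze's theorem, extend
$\varphi_{k+1}-\varphi_k$ from $\cG_{k+1}$ to a continuous function on $\cR$ bounded
by $\tau_k$. If $\cG_{k+1}$ is empty, take the zero function. Let $\Phi$ be the sum
of $\varphi_0$ and all these extensions. Then $\Phi$ is continuous on $\cR$, and
\begin{equation}\label{eq:Phi}
|\Phi-\varphi_k|\le2\tau_k\qquad\text{on }\cG_k .
\end{equation}
In particular, $\Phi$ has opposite signs on the two given sides. By (T1), the set
$\{\Phi=0\}$ contains a continuum $\Gamma_0$ with $\diam\Gamma_0\ge e^{-n_0}$.

\emph{Step 3: avoiding double resonances.} We construct continua
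$\Gamma_0\supset\Gamma_1\supset\cdots$ with $\Gamma_k\subset\cG_k$ and
$\diam\Gamma_k\ge e^{-n_k}$. Suppose that $\Gamma_k$ is given.

For $\om\in\Gamma_k$ we have $|\varphi_k(\om)|\le2\tau_k\le\delta_{\ell_k}$ by
\eqref{eq:Phi}. If $c$ is a corresponding unit eigenvector of $F_k$, then
$\|U_kc\|\ge1$ and $\|(H_{\Lam^k}-E)U_kc\|\le\delta_{\ell_k}$. Thus
$\gamma_{\ell_k}(0)\le\delta_{\ell_k}$. By Lemma~\ref{lem:msa}(ii), every phase in
$\Gamma_k$ carries an $n_k$-mode with region in $\Lam^k$.

Take $\om\in\Gamma_k$. By (T2), a subcontinuum of $\Gamma_k$ joins $\om$ to the sphere
of radius $e^{-n_k}/3$ about $\om$, inside the corresponding ball. Choose an
orthonormal basis $f,f'$ of the plane of $\cR$ with $f$ pointing from $\om$ to a
point where this sphere is reached. By connectedness, $\Gamma_k$ contains points
\[
\om_i=\om+ie^{-2n_k}f+t_if',\qquad|t_i|\le e^{-n_k},\qquad1\le i\le M .
\]
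Since (c) is excluded at scale $n_k$, one of the $\om_i$ carries no $n_k$-mode with
region disjoint from $\Lam^k$. By Lemma~\ref{lem:msa}(ii), at this phase
\[
\gamma_{\ell_k}(x)>2\delta_{\ell_k}\qquad\text{whenever }
2r(\ell_k)<|x|\le2\ell_{k+1}.
\]
By \eqref{eq:hol}, these sites remain $\ell_k$-regular for all phases in the closed
ball of radius $\delta_{\ell_k}^2$ about $\om_i$. This radius is less than
$\frac12\diam\Gamma_k$. Let $\Gamma_{k+1}$ be the component of $\om_i$ in the
intersection of $\Gamma_k$ with the ball. Then $\Gamma_{k+1}\subset\cG_{k+1}$, and
(T2) gives $\diam\Gamma_{k+1}\ge\delta_{\ell_k}^2\ge e^{-n_{k+1}}$.

\emph{Step 4: the eigenfunction.} Let $\om\in\bigcap_k\Gamma_k$. By \eqref{eq:conv},
$U_k\to U$ and $F_k\to F$ in norm. By \eqref{eq:Phi}, the largest eigenvalue of $F$ is
$\Phi(\om)=0$. Take $c\ne0$ with $Fc=0$. Then $Uc\in\ell^2(\Z^d)$ is nonzero, and
\eqref{eq:schur} and \eqref{eq:Y} give $(H(\om)-E)Uc=0$.
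\end{proof}

\subsection{Energies away from the edges}

Let $E_\pm$ be defined as in Theorem~\ref{thm}, for the rescaled operator. Put
$t_0=\delta_{L_1^q}=\exp(-L_1^{q/2})$.

\begin{lemma}\label{lem:bulk}
Every $E\in[E_-+t_0,E_+-t_0]$ is an eigenvalue of some $H(\om)$.
\end{lemma}

\begin{proof}
We have $E_+\le\max v+2d\eps_0$ and $E_-\ge\min v-2d\eps_0$. So there are points
$\om_\pm\in\R^\nu$ with $\pm(v(\om_\pm)-E)\ge3t_0/4$. Since $\nu\ge2$, we can form a
rectangle $\cR$ having $[\om_-,\om_+]$ as one side and two sides of length $t_0^2$
starting at $\om_\pm$. On these two sides, $\pm(v-E)\ge t_0/2$.

We apply Lemma~\ref{lem:cont} in case (I). Its hypotheses hold, because
$t_0/2>2\exp(-L_2^{2/3})$ and $t_0^2\ge\exp(-L_1^q)=e^{-(L_2)_-}$.
\end{proof}

\subsection{Energies near the edges}

Near an edge the level set may be very small, and a double resonance could cover it
entirely. We therefore absorb the resonances of the first scales into the cube $C$.

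\begin{lemma}\label{lem:edge}
Every $E$ with $0<E_+-E\le t_0$ or $0<E-E_-\le t_0$ is an eigenvalue of some $H(\om)$.
\end{lemma}

\begin{proof}
Goodness is preserved when $(v,\eps,E)$ is replaced by $(-v,-\eps,-E)$, so it suffices
to treat the upper edge. Put $t=E_+-E$, and let $\ell\ge L_1$ be the largest integer
with $t\le\delta_{\ell^q}$. Then
\begin{equation}\label{eq:t}
\exp(-2\ell^{q/2})\le t\le\eta_\ell/2 .
\end{equation}
We shall use the bound $H_D(\om)\le E_+$, valid for all $D$ and $\om$.

\emph{A phase near the top.} Let $L'=\ell^{q+1}$. Suppose that all sites were
$L'$-regular at the energy $E_+$, for all phases. By \eqref{eq:inv}, the spectra of all
$H_D(\om)$ would lie below $E_+-\delta_{L'}^2/2$. So would those of all $H(\om)$,
contrary to the definition of $E_+$. After a translation, we thus obtain a phase
$\om_+$ and a region $D_+\subset\Lam_{L'}(0)$ with
\begin{equation}\label{eq:top}
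\max\spec H_{D_+}(\om_+)\ge E_+-\delta_{L'}\ge E+3t/4 .
\end{equation}

\emph{A regular annulus.} From here on, regularity refers to the energy $E$. Consider
the annuli $\Lam_{2L}(0)\setminus\Lam_{\lfloor L/2\rfloor}(0)$ with $L=5^j\ell^{q^2}$,
$1\le j\le J+1$. They lie in $\Lam_{\ell^{q^2+1}}(0)$, at mutual distances greater than
$2\ell$. By Lemma~\ref{lem:msa}(iii), on one of them $\gamma_\ell>2\delta_\ell$ at the
phase $\om_+$. Let $\ell_0$ be the corresponding $L$, and put
$C=\Lam_{\lfloor\ell_0/2\rfloor}(0)$. Then $C\supset D_+$, $\ell_0>L_2$ and
$(\ell_0)_-\ge\ell^q$.

By \eqref{eq:hol}, the sites of this annulus are $\ell$-regular for all phases in the
ball $\mathcal B$ of radius $\delta_\ell^2$ about $\om_+$. Hence (II) holds for any
rectangle in $\mathcal B$.

\emph{The positive side.} On $\mathcal B$, \eqref{eq:inv} gives
$\dist(E,\spec H_{D_0})\ge\delta_\ell^2/2>t$. Since $H_{D_0}\le E+t$, it follows that
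$H_{D_0}<E$. By \eqref{eq:schur}, $F_0\ge H_C-E$. Together with \eqref{eq:top} and
\eqref{eq:hol}, this gives
\[
\varphi_0(\om)\ge t/2\qquad\text{for }|\om-\om_+|\le t^2 .
\]

\emph{The negative side.} Since (b) is excluded at scale $\ell$, some phase
$\om_-=\om_++ie^{-2\ell}e_1$ with $1\le i\le J+1$ carries no $\ell$-mode. By
Lemma~\ref{lem:msa}(iv), $H_{\Lam^0}(\om_-)$ has no eigenvalue within $\eta_\ell\ge2t$
of $E$. As $H_{\Lam^0}\le E+t$, we get $H_{\Lam^0}(\om_-)\le E-2t$. Hence
$H_{\Lam^0}(\om)\le E-t$ for $|\om-\om_-|\le t^2$. For these $\om$ and any unit vector
$c$,
\[
\langle c,F_0c\rangle=\langle U_0c,(H_{\Lam^0}-E)U_0c\rangle\le-t\|U_0c\|^2\le-t,
\]
so $\varphi_0(\om)\le-t$.

Finally, let $\cR=[\om_+,\om_-]+[0,t^2]\,e_2$. This rectangle lies in $\mathcal B$. By
\eqref{eq:t}, $t/2>2\tau_0$ and $t^2\ge\exp(-\ell^q)\ge e^{-(\ell_0)_-}$.
Lemma~\ref{lem:cont} applies in case (II).
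\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm}]
By Lemma~\ref{lem:good}, almost every hull satisfies the assumption made at the start
of Section~\ref{sec:msa}. The resulting $\eps_0$ does not depend on $\alpha\in\fA$. For
$|\eps|\le\eps_0$, Lemmas~\ref{lem:bulk} and~\ref{lem:edge} cover all of $(E_-,E_+)$. If
$T_\alpha$ is minimal, the spectrum is a closed set independent of $\om$. It therefore
equals $[E_-,E_+]$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Take $a_m=e^{-|m|^2}$, and $\kappa\in(1/2,1]$ such that $X\subset C^\kappa$. The law of
the random series in \eqref{eq:ens} has compact support in $X$. For a fixed family
$\{T_\alpha,\alpha\in\fA\}$, the hulls which are not $\ell$-good form a closed set, by
compactness of the parameters in (a)--(c). So the hulls which are $\ell$-good for all
large $\ell$ form a Borel set. It is prevalent, by Lemma~\ref{lem:good} with an
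arbitrary $v_0\in X$. The proof of Theorem~\ref{thm} applies to each of its elements. It
remains to intersect these sets over the countably many families which exhaust the
Diophantine shifts and skew shifts.
\end{proof}

\end{document}
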